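# A short proof of the spectral gap in simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of He and de Saxcé that a subgroup of $\mathrm{SL}_d(\mathbb Z)$ with simple Zariski closure expands modulo all integers. The argument also applies to semisimple groups.

**Contents.** Introduction · 1. Congruence subgroups and Fourier decay · 2. Levels with large exponents · 3. Levels with bounded exponents · 4. Arbitrary levels · 5. Semisimple groups · A. Reduction to a congruence subgroup · B. The logarithm

## Introduction

Fix a subgroup $\Gamma$ of $\mathrm{SL}_d(\mathbb Z)$. Its reductions modulo all positive integers fit together into a compact group $\Omega$, the closure of $\Gamma$ in $\mathrm{SL}_d(\widehat{\mathbb Z})$. Let $\Gamma$ act by left translation on the space $L^2_0(\Omega)$ of functions with zero Haar integral. The action has a *spectral gap* if, for some finite $S\subset\Gamma$ and some $\varepsilon>0$,
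$$\max_{s\in S}\|s\cdot f-f\|\ge\varepsilon\|f\|\qquad\text{for all } f\in L^2_0(\Omega).$$
As in [HS1], an algebraic group is called *simple* if its Lie algebra is simple over $\mathbb C$. It need not be connected or simply connected. Our aim is a new proof of the main theorem of He and de Saxcé [HS1].

**Theorem 1 (Spectral gap).** *If the Zariski closure of $\Gamma$ is simple, the action of $\Gamma$ on $\Omega$ has a spectral gap.*

The theorem is often used in one of the following forms.

**Corollary (Expanders and random walks).** *Let $\Gamma$ be as in Theorem 1.*

1. *For any finite symmetric generating set, the Cayley graphs of $\Gamma \bmod q$, $q\ge1$, are expanders, and have diameter $O(\log q)$.*
2. *Let $\mu$ be a symmetric probability whose support generates $\Gamma$. The spectrum of the convolution operator $T_\mu$ on $L^2_0(\Omega)$ does not contain $1$. Moreover $\|T_\mu\|<1$ if the support of $\mu*\mu$ generates a dense subgroup of $\Omega$. (Otherwise $-1$ is an eigenvalue.)*

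Indeed, the elements of $S$ are words in any given generating set, and $\langle f-T_\mu f,f\rangle=\frac12\int\|g\cdot f-f\|^2\,d\mu(g)$. For the bound on the norm, apply this to $\mu*\mu$.

Bourgain and Varjú [BV] proved Theorem 1 for Zariski-dense subgroups of $\mathrm{SL}_d$, and [HS1] follows their strategy. That proof rests on two earlier theorems. One is expansion modulo square-free integers [SGV]. The other is the equidistribution of linear random walks on the torus [BFLM, HS2]. From these it derives a growth statement for product sets, and then runs the method of Bourgain and Gamburd [BG1].

We quote the same two theorems, together with strong approximation, and replace everything that is built on them. The deduction uses no product sets, Balog–Szemerédi–Gowers lemma, flattening or quasirandomness. It also avoids the study of sections of $G(\mathbb Z/p^2\mathbb Z)\to G(\mathbb Z/p\mathbb Z)$, the Campbell–Hausdorff formula, and the construction of an element with prescribed valuations.

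We work instead with one almost invariant vector in one irreducible representation. After a standard reduction, each irreducible representation of $\Omega$ has a *level* and a *gap*, defined in Part 1. Two opposite kinds of level are treated first.

**Proposition 1 (Large exponents).** *There is $L$ such that the nontrivial irreducible representations of level $q\ge\operatorname{rad}(q)^L$ have gaps bounded away from zero.*

**Proposition 2 (Bounded exponents).** *For each $M$, the nontrivial irreducible representations of level $q\mid\operatorname{rad}(q)^M$ have gaps bounded away from zero.*

Proposition 1 follows from a bounded number of applications of the Cauchy–Schwarz inequality, which move the random walk into a subgroup that acts by commuting operators. Proposition 2 starts from a lemma of linear algebra: the translates of an almost invariant vector under a suitable normal subgroup span most of the representation. For a general level, two applications of the same lemma give incompatible inequalities between dimensions.

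Several ideas come from earlier work. The use of the torus theorem in the adjoint representation, and the two-sided walk in Proposition 1.4, are from [BV]. Part 2 is a form of van der Corput differencing, and descending the congruence filtration by commutators is familiar from the Solovay–Kitaev argument and from [BG2]. The use of the Powers–Størmer inequality on almost invariant states goes back to Connes [C] and Bekka [Be]. Proposition 2 is a theorem of Salehi Golsefidy [SG], which we reprove. The closest antecedent of our proof of it is the work of Lindenstrauss and Varjú [LV] on $\mathbb F_p^d\rtimes\mathrm{SL}_d(\mathbb F_p)$, which also uses the gap of the quotient to make moduli of Fourier coefficients nearly constant. Gaps in extensions and in products are studied by the Bourgain–Gamburd method in [SS].

Part 1 puts the two quoted theorems in the form we need. Parts 2 and 3 prove the two propositions, and Part 4 proves Theorem 1. Part 5, which is not needed for Theorem 1, extends it to semisimple groups, and so to groups that are only $\mathbb Q$-simple. Two short appendices contain standard material.

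**Summary of notation**

- $\operatorname{val}_p$: the $p$-adic valuation.
- $\operatorname{rad}(q)$: the product of the primes dividing $q$.
- $\sigma_0(m)=m^{o(1)}$: the number of divisors of $m$.
- $G$: the Zariski closure of $\Gamma$.
- $\mathfrak g=\operatorname{Lie}(G)\cap M_d(\mathbb Z)$, and $R=\operatorname{End}_{\mathbb Z}(\mathfrak g)$.
- $\|\cdot\|_1$, $\|\cdot\|_2$, $\|\cdot\|$: the trace, Hilbert–Schmidt and operator norms.
- Representations are continuous, unitary and finite-dimensional.

## 1. Congruence subgroups and Fourier decay

This part fixes the setting and recalls the two theorems on which the proof rests.

### 1.1 Levels and weights

By Appendix A, we may assume that $G$ is connected, that $\Gamma$ is finitely generated, and that $\Omega=\Omega_1$, where
$$\Omega_q=\{g\in G(\widehat{\mathbb Z}) : g\equiv1 \bmod kq\}$$
for a fixed even integer $k$. These groups are products over the primes, and
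$$\Omega_a\Omega_b=\Omega_{\gcd(a,b)},\quad \Omega_a\cap\Omega_b=\Omega_{\operatorname{lcm}(a,b)},\quad[\Omega_a,\Omega_b]\subset\Omega_{ab},\quad[\Omega_b:\Omega_{ab}]\le a^{d^2}.\tag{1}$$
In particular $\Omega/\Omega_{ab}=\Omega/\Omega_a\times\Omega/\Omega_b$ for coprime $a$ and $b$. The *level* of an irreducible representation $\rho$ is the least $q$ with $\Omega_q\subset\ker\rho$. It divides every other such $q$.

The next lemma is proved in Appendix B.

**Lemma 1.1 (Logarithm).** *If $\operatorname{rad}(c)\mid b$, there is a surjection $\ell:\Omega_b\to\mathfrak g/c\mathfrak g$ such that $\ell(1)=0$, $\ell(hgh^{-1})=\operatorname{Ad}(h)\ell(g)$ for $h\in\Omega$, and, for every $c'\mid c$,*
$$g\Omega_{bc'}=g'\Omega_{bc'}\iff\ell(g)\equiv\ell(g')\bmod c'.$$
*If $c\mid b$, then $\ell$ induces an isomorphism of groups $\Omega_b/\Omega_{bc}\simeq\mathfrak g/c\mathfrak g$.*

Restrict an irreducible representation of a finite group to an abelian normal subgroup. The characters that occur are called its *weights*. By Clifford's theorem, they form one orbit under conjugation and have equal multiplicities.

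**Lemma 1.2.** *If $\rho$ is irreducible of level $q$ and $c^2\mid q$, its weights on $\Omega_{q/c}/\Omega_q\simeq\mathfrak g/c\mathfrak g$ have order $c$.*

*Proof.* They all have the same order. If it divided $c/p$ for a prime $p$, then $\rho$ would be trivial on $\Omega_{q/p}$. ∎

### 1.2 Square-free levels

Let $S\ni1$ be a finite symmetric generating set of $\Gamma$, and let $\mu$ be the uniform probability on $S$. The *gap* of a representation $\pi$ is $1$ minus the largest eigenvalue of $\pi(\mu)$. It is positive if $\pi$ is irreducible and nontrivial, because $\Gamma$ is dense in $\Omega$. For a vector $w$, put
$$\delta(w)=\max_{s\in S}\|\pi(s)w-w\|.$$
We have $\langle w-\pi(\mu)w,w\rangle=\frac1{2|S|}\sum_s\|\pi(s)w-w\|^2$. So some unit vector $v$ has $\delta(v)^2\le2|S|\operatorname{gap}(\pi)$. In the other direction, let $w'$ be the projection of $w$ to the sum of the irreducible subrepresentations of gap at least $\varepsilon$. Then
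$$2\varepsilon\|w'\|^2\le\delta(w)^2.\tag{2}$$
By the Peter–Weyl theorem, Theorem 1 says that the nontrivial irreducible representations of $\Omega$ have gaps bounded away from zero.

**Theorem A (Salehi Golsefidy–Varjú [SGV, Theorem 1]).** *Let a finite symmetric set generate $\Gamma'\subset\mathrm{SL}_d(\mathbb Z)$, and suppose that the identity component of the Zariski closure of $\Gamma'$ is perfect. Then the Cayley graphs of $\Gamma'\bmod r$, for $r$ square-free, are expanders.*

**Corollary 1.3.** *For a suitable $S$, the nontrivial irreducible representations of square-free level have gaps bounded away from zero.*

*Proof.* Include in $S$ generators of the finite-index subgroup $\Gamma'=\Gamma\cap\Omega_k$. An irreducible representation of square-free level has the form $\rho_0\otimes\rho'$, where the level of $\rho_0$ divides $k$ and the level $r$ of $\rho'$ is prime to $k$. The group $\Gamma'$ acts trivially in $\rho_0$, and $\Omega/\Omega_r=\Gamma'\bmod r$ by (1). So Theorem A applies when $r>1$. Only finitely many representations have $r=1$. ∎

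We fix such a set $S$ from now on.

### 1.3 Fourier decay in the adjoint representation

The following theorem extends [BFLM]. We state it for finitely supported measures.

**Theorem B (He–de Saxcé [HS2, Theorem 1.2]).** *Let $\nu$ be a finitely supported probability on $\mathrm{SL}_D(\mathbb Z)$, $D\ge2$. Suppose that the semigroup it generates acts irreducibly on $\mathbb R^D$ and has connected Zariski closure. Let $\alpha>0$ be smaller than the top Lyapunov exponent of $\nu$. Then there is $C_0$ with the following property. If $y\in\mathbb T^D$, $a\in\mathbb Z^D\setminus\{0\}$ and $0<\eta<\frac12$ satisfy*
$$|\widehat{\nu^{*n}*\delta_y}(a)|\ge\eta\qquad\text{for some } n\ge C_0\log(\|a\|/\eta),$$
*then $y$ is within $e^{-\alpha n}$ of a rational point of denominator at most $(\|a\|/\eta)^{C_0}$.*

The Lyapunov exponent is positive by Furstenberg's theorem [F], since the action is strongly irreducible and unbounded. Theorem B is used only through the next statement.

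**Proposition 1.4 (Fourier decay).** *There are $C\ge1$ and $0<\tau<1$ with the following property. Let $\psi$ be a character of $(R,+)$ of finite order $m$. Let $h$ have law $\mu^{*n}$ with $n\ge C\log m$ even, or let $h$ be Haar distributed on $\Omega$. Then*
$$|\mathbb E\,\psi(\operatorname{Ad}h)|\le Cm^{-\tau}\qquad\text{and}\qquad\max_\zeta\,\mathbb P[\psi(\operatorname{Ad}h)=\zeta]\le Cm^{-\tau}.$$

*Proof.* For the first bound we may assume that $m$ is large. Consider the maps $T\mapsto\operatorname{Ad}(s)\,T\operatorname{Ad}(s')$ of $R$, with $s$ and $s'$ independent of law $\mu$. They define a random walk on the dual torus $\widehat R$. Its Zariski closure is an image of $G\times G$, so it is connected. It acts irreducibly, because $\mathfrak g_{\mathbb C}\otimes\mathfrak g_{\mathbb C}^*$ is irreducible under $G\times G$.

Start this walk at $\psi$. After $n/2$ steps, its Fourier coefficient at $1\in R$ is $\mathbb E\,\psi(\operatorname{Ad}h)$. Suppose that this has modulus at least $\eta=m^{-1/(2C_0)}$. Theorem B gives a point of order less than $m$ within $e^{-\alpha n/2}$ of $\psi$. Such a point differs from $\psi$, so its distance from $\psi$ is at least $m^{-2}$. This is impossible if $C$ is large.

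For the second bound, at most $e$ powers of $\psi$ have a given order $e\mid m$. Hence
$$\mathbb P[\psi(\operatorname{Ad}h)=\zeta]\le\frac1m\sum_{j=1}^m|\mathbb E\,\psi^j(\operatorname{Ad}h)|\le\frac Cm\sum_{e\mid m}e^{1-\tau}\le C\sigma_0(m)m^{-\tau},$$
and it remains to halve $\tau$ and enlarge $C$. The Haar case follows by letting $n\to\infty$. ∎

For $X\in\mathfrak g/c\mathfrak g$ and a character $\xi$ of $\mathfrak g/c\mathfrak g$, define $\psi_{\xi,X}(T)=\xi(TX)$. If $X$ has order $c$, then $RX=\mathfrak g/c\mathfrak g$, so $\psi_{\xi,X}$ has the same order as $\xi$. Thus, when $X$ and $\xi$ both have order $c$, and $h$ is as in the proposition with $m=c$,
$$|\mathbb E\,\xi(\operatorname{Ad}(h)X)|\le Cc^{-\tau},\tag{3}$$
$$\max_{X'}\,\mathbb P[\operatorname{Ad}(h)X=X']\le Cc^{-\tau},\tag{4}$$
$$|\Omega\cdot\xi|\ge c^\tau/C.\tag{5}$$
For (5), take $h$ Haar distributed and note that $|\Omega\cdot\xi|^{-1}\le\mathbb P[\xi(\operatorname{Ad}(h)X)=\xi(X)]$.

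## 2. Levels with large exponents

We now prove Proposition 1. In this part $\rho$ is irreducible of level $q$, and $v$ is a unit eigenvector of $\rho(\mu)$ with eigenvalue $\lambda=1-\operatorname{gap}(\rho)$. The random element $h$ has law $\mu^{*n}$, where $n=2\lceil C\log q\rceil$.

### 2.1 Random conjugates

For $z\in\Omega$, let $m(z)$ be the least divisor $m$ of $q$ with $z\in\Omega_{q/m}$. By (1), it divides every other such $m$.

For $m\mid q$, call a random element *$m$-spread* if it takes values in $\Omega_{q/m}$ and, for every $b\mid m$, it falls in each coset of $\Omega_{bq/m}$ with probability at most $Cb^{-\tau}$. For example, $h$ is $q$-spread. This follows from (4), since the coset $h\Omega_b$ determines the action of $h$ on $\mathfrak g/b\mathfrak g$.

**Lemma 2.1.** *Let $z\in\Omega$ and $m=m(z)$.*

1. *If $\operatorname{rad}(m)\mid q/m$, then $hzh^{-1}$ is $m$-spread.*
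2. *If $m^2\mid q$, then $\|\mathbb E\,\rho(hzh^{-1})\|\le Cm^{-\tau}$.*

*Proof.* Take $\ell:\Omega_{q/m}\to\mathfrak g/m\mathfrak g$ from Lemma 1.1, and put $X=\ell(z)$. By minimality of $m$, the element $X$ is nonzero modulo each prime dividing $m$. So $X\bmod b$ has order $b$ for every $b\mid m$. The coset $hzh^{-1}\Omega_{bq/m}$ determines $\operatorname{Ad}(h)X\bmod b$, and (4) gives the first claim.

If $m^2\mid q$, the operator $\mathbb E\,\rho(hzh^{-1})$ acts on the weight space of $\xi$ by the scalar $\mathbb E\,\xi(\operatorname{Ad}(h)X)$. Lemma 1.2 and (3) give the second claim. ∎

### 2.2 Descent in the congruence filtration

The next lemma replaces a spread element by the random conjugates of an element that lies deeper in the filtration, but not too deep.

**Lemma 2.2 (Differencing).** *If $Y$ is $m$-spread and $a\mid m$, then*
$$\lambda^{2n}\|\mathbb E\,\rho(Y)v\|^2\le C\sigma_0(m)\,a^{d^2}m^{-\tau/2}+\max_z\|\mathbb E\,\rho(hzh^{-1})v\|.$$
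*The maximum is over $z\in\Omega$ with $m(z)\mid m/a$ and $m(z)\ge m^{1/2}$. It is zero if there is no such $z$.*

*Proof.* Put $N=\Omega_{aq/m}$. Let $Y'$ be a conditionally independent copy of $Y$ given the coset $YN$, and take $h$ independent of $(Y,Y')$. Put $z=Y'^{-1}Y$. Then $z\in N$, so $m(z)\mid m/a$. Since $\mathbb E\,\rho(h^{-1})v=\lambda^nv$, the Cauchy–Schwarz inequality gives
$$\begin{aligned}\lambda^{2n}\|\mathbb E\,\rho(Y)v\|^2=\|\mathbb E\,\rho(Yh^{-1})v\|^2&\le\mathbb E\,\big\|\mathbb E[\rho(Yh^{-1})v\mid YN,h]\big\|^2\\&=\mathbb E\,\langle\rho(hzh^{-1})v,v\rangle\le\mathbb E_z\|\mathbb E_h\,\rho(hzh^{-1})v\|.\end{aligned}$$
The last norm is at most $1$, so it remains to bound $\mathbb P[m(z)<m^{1/2}]$.

On that event, $Y'\in Y\Omega_{bq/m}$ for some $b\mid m$ with $b>m^{1/2}$. Fix $b$. Given that $Y$ lies in a coset $\kappa$ of $N$, this has probability at most $Cb^{-\tau}/\mathbb P[Y\in\kappa]$. By (1), there are at most $a^{d^2}$ cosets $\kappa$ in $\Omega_{q/m}$. So the unconditional probability is at most $Ca^{d^2}b^{-\tau}$. Now sum over $b$. ∎

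*Proof of Proposition 1.* Put $K=\lceil8d^2/\tau\rceil$ and $L=2^KK$. Suppose that $\lambda\to1$ along a sequence of nontrivial $\rho$ with $q\ge\operatorname{rad}(q)^L$. Then $q\to\infty$ and $\lambda^n=q^{-o(1)}$. For $0\le j\le K$, we construct a divisor $m_j$ of $q$ and an $m_j$-spread element $Y_j$ such that
$$m_j\ge q^{2^{-j}}\qquad\text{and}\qquad\|\mathbb E\,\rho(Y_j)v\|\ge q^{-o(1)}.$$

Start with $m_0=q$ and $Y_0=h$. Given $m_j$ and $Y_j$ with $j<K$, apply Lemma 2.2 with
$$a=\prod_pp^{\lceil\operatorname{val}_p(m_j)/K\rceil}\le m_j^{1/K}\operatorname{rad}(q)\le m_j^{2/K}.$$
The first term on its right side is at most $C\sigma_0(m_j)m_j^{-\tau/4}$, which is below a fixed negative power of $q$. Its left side is $q^{-o(1)}$. So there is $z$ with
$$m(z)\mid m_j/a,\qquad m(z)\ge m_j^{1/2},\qquad\|\mathbb E\,\rho(hzh^{-1})v\|\ge q^{-o(1)}.$$
Put $m_{j+1}=m(z)$ and $Y_{j+1}=hzh^{-1}$. Since $m_{j+1}\mid m_1\mid q/\operatorname{rad}(q)$, Lemma 2.1(1) shows that $Y_{j+1}$ is $m_{j+1}$-spread.

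Each step multiplies every exponent of $m_j$ by at most $1-1/K$. As $(1-1/K)^K<\frac12$, we get $m_K^2\mid q$. Lemma 2.1(2) now gives
$$q^{-o(1)}\le\|\mathbb E\,\rho(Y_K)v\|\le Cq^{-\tau2^{-K}},$$
a contradiction. ∎

## 3. Levels with bounded exponents

Proposition 2 follows from Corollary 1.3 by $\lceil\log_2M\rceil$ applications of the following statement, which this part proves.

**Proposition 3.1 (Squaring the level).** *For each $\varepsilon>0$ there is $\varepsilon'>0$ such that the following holds for every $b\ge1$. If all nontrivial irreducible representations of $\Omega/\Omega_b$ have gap at least $\varepsilon$, then those of $\Omega/\Omega_{b^2}$ have gap at least $\varepsilon'$.*

### 3.1 The span of an almost invariant vector

The following lemma will be used again in Part 4.

**Lemma 3.2 (Large span).** *Let $(\rho,V)$ be irreducible, $v\in V$ a unit vector, $N=\Omega_b$ and $\varepsilon>0$. Let $\Delta$ be the sum of $(\dim\sigma)^2$ over the irreducible representations $\sigma$ of $\Omega/N$ of gap less than $\varepsilon$, the trivial one included. Then*
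$$\dim\operatorname{span}\rho(N)v\ge\Big(1-\frac{\delta(v)}\varepsilon\Big)\frac{\dim V}\Delta.$$
*If $\Delta=1$, the square root of $A=\int_N\rho(x)vv^*\rho(x)^{-1}\,dx$ is within $(\delta(v)/\varepsilon)^{1/2}$ of a scalar in Hilbert–Schmidt norm.*

*Proof.* The operator $A$ is positive, has trace $1$ and commutes with $\rho(N)$. Its image is the span of $\rho(N)v$. Let $\Omega$ act on $\operatorname{End}V$ by conjugation. Then $A^{1/2}$ is a unit vector fixed by $N$.

Since $N$ is normal, $\rho(s)A\rho(s)^{-1}$ is the same average formed with $\rho(s)v$ in place of $v$. For $s\in S$, it is therefore within $2\delta(v)$ of $A$ in trace norm. The Powers–Størmer inequality [PS, Lemma 4.1] states that $\|P^{1/2}-Q^{1/2}\|_2^2\le\|P-Q\|_1$ for positive operators $P$ and $Q$. It gives $\delta(A^{1/2})^2\le2\delta(v)$.

Let $B$ be the projection of $A^{1/2}$ to the sum of the irreducible subrepresentations of gap less than $\varepsilon$. By (2),
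$$1-\|B\|_2^2=\|A^{1/2}-B\|_2^2\le\delta(v)/\varepsilon.$$
If $\Delta=1$, then $B$ is invariant, hence scalar. This proves the second claim.

For the first claim we may assume $B\ne0$. A cyclic representation contains each $\sigma$ at most $\dim\sigma$ times. So the conjugates of $B$ span a space $W$ of dimension at most $\Delta$. Take an orthonormal basis $(B_i)$ of $W$ with $B_1=B/\|B\|_2$. The operator $\sum B_i^*B_i$ is the same for all orthonormal bases, so it commutes with $\rho(\Omega)$. By Schur's lemma it is the scalar $\dim W/\dim V$. Hence $\|B_1\|^2\le\Delta/\dim V$, and
$$\|B\|_2^2=|\langle A^{1/2},B_1\rangle|^2\le(\operatorname{Tr}A^{1/2})^2\,\|B_1\|^2\le\operatorname{rank}(A)\,\frac\Delta{\dim V}.\qquad∎$$

### 3.2 From level $b$ to level $b^2$

We show that the matrix coefficient of an almost invariant vector takes no values of intermediate size. As it varies slowly along the Cayley graph, it must then be large everywhere.

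*Proof of Proposition 3.1.* Suppose that the statement fails for some $\varepsilon$. Then there is a sequence of integers $b$ satisfying the hypothesis, with nontrivial irreducible representations $(\rho,V)$ of $\Omega/\Omega_{b^2}$ and unit vectors $v$ such that $\delta(v)=o(1)$. Put $N=\Omega_b$. Let $\Xi$ be the set of weights of $\rho$ on $N/\Omega_{b^2}\simeq\mathfrak g/b\mathfrak g$, and write $v=\sum_{\xi\in\Xi}v_\xi$.

**Step 1: the components of $v$.** The span of $\rho(N)v$ has dimension at most $|\Xi|$. By Lemma 3.2 with $\Delta=1$, the common multiplicity of the weights is eventually $1$. Then $A^{1/2}$ is diagonal with entries $\|v_\xi\|$, and it is within $o(1)$ of a scalar. After moving $v$ by $o(1)$, we may assume that
$$\|v_\xi\|=|\Xi|^{-1/2}\qquad\text{for all }\xi\in\Xi.$$
Put $\varphi(g)=\langle\rho(g)v,v\rangle$. Let $Z$ be the group of $x\in N$ for which $\rho(x)$ is scalar. Then $|\varphi|$ is constant on cosets of $Z$.

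**Step 2: moments on $N$.** We claim that there is an integer $t\ge1$, depending only on $\Gamma$, such that
$$\sum_{x\in N/Z,\ x\ne1}|\varphi(x)|^{2t}\le0.01.\tag{6}$$
For a character $\psi$ of $R$ of finite order, put $I(\psi)=\int_\Omega\psi(\operatorname{Ad}h)\,dh$. At most $m^{\operatorname{rank}R}$ characters have order $m$. By Proposition 1.4, the series
$$\sum_{\psi:\ |I(\psi)|<1}|I(\psi)|^{2t}$$
converges for large $t$. By dominated convergence, we can choose $t$ so that its sum is at most $0.01$.

Fix $\xi\in\Xi$. For $x\in N$, the diagonal entries of $\rho(x)$ are the values $\psi_{\xi,\ell(x)}(\operatorname{Ad}h)$. So distinct cosets of $Z$ give distinct characters $\psi_{\xi,\ell(x)}$. The mean of the diagonal entries is $\varphi(x)=I(\psi_{\xi,\ell(x)})$, and it has modulus less than $1$ unless $x\in Z$. This proves (6).

**Step 3: moments on the cosets of $N$.** We claim that for each fixed $j\ge1$, uniformly in $g\in\Omega$,
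$$\sum_{x\in N/Z}|\varphi(gx)|^{2j}=(1+o(1))\sum_{x\in N/Z}|\varphi(x)|^{2j}.\tag{7}$$
Let $\pi=(\rho\otimes\bar\rho)^{\otimes j}$, and let $w$ be the projection of $(v\otimes\bar v)^{\otimes j}$ to the $N$-fixed vectors. This projection commutes with $\pi(\Omega)$, so
$$\langle\pi(g)w,w\rangle=\int_N|\varphi(gx)|^{2j}\,dx.$$
Explicitly, $w$ is the sum of the vectors $v_{\xi_1}\otimes\bar v_{\xi_2}\otimes\dots\otimes\bar v_{\xi_{2j}}$ over the nonempty set
$$\mathcal T=\{(\xi_1,\dots,\xi_{2j})\in\Xi^{2j}:\ \xi_1\bar\xi_2\cdots\xi_{2j-1}\bar\xi_{2j}=1\}.$$
These vectors are orthogonal and of equal length. The group $\Omega$ preserves $\mathcal T$ and is transitive on $\Xi$. So each coordinate of a uniform element of $\mathcal T$ is uniform in $\Xi$.

For $s\in S$, Step 1 lets us write $\rho(s)v=\sum\theta(\xi)v_\xi$ with $|\theta|=1$. With uniform probabilities on $\mathcal T$ and $\Xi$,
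$$\frac{\|\pi(s)w-w\|}{\|w\|}=\big\|\theta(\xi_1)\overline{\theta(\xi_2)}\cdots\overline{\theta(\xi_{2j})}-1\big\|_{L^2(\mathcal T)}\le2j\,\|\theta-1\|_{L^2(\Xi)}\le2j\,\delta(v).$$
The vector $w$ lies in a representation of $\Omega/N$. By (2), it is within $o(\|w\|)$ of an $\Omega$-invariant vector. Hence $\langle\pi(g)w,w\rangle=(1+o(1))\|w\|^2$, which is (7).

**Step 4: conclusion.** Put $f=|\varphi|^{2t}$. Use (6), and (7) with $j=t$ and $j=2t$. Far enough along the sequence, every $g\in\Omega$ satisfies
$$\sum_{x\in N/Z}f(gx)\le1.02\qquad\text{and}\qquad\sum_{x\in N/Z}f(gx)^2\ge0.99.$$
So one of the numbers $f(gx)$ is at least $0.97$, and the others are at most $0.05$. In particular $f$ takes no value in $(0.05,\,0.97)$. But $f(1)=1$, and $|f(sg)-f(g)|\le2t\,\delta(v)=o(1)$ for $s\in S$. Since $S$ generates $\Omega/\Omega_{b^2}$, it follows that $f\ge0.97$ everywhere.

By (6), this forces $N=Z$. So there is only one weight, and $\dim V=1$. By (5), the order $c$ of that weight is at most $C^{1/\tau}$. The character $\rho^c$ of $\Omega/N$ tends to $1$ on $S$, so by hypothesis it is eventually trivial. The numbers $\rho(s)$ are then roots of unity of bounded order that tend to $1$. Hence $\rho$ is eventually trivial, a contradiction. ∎

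## 4. Arbitrary levels

It remains to combine the two propositions. We write a representation as a tensor product and compare the dimensions of the factors in two ways.

*Proof of Theorem 1.* Take $L$ from Proposition 1, and choose an integer $M$ with
$$2^{\tau M-L(d^2+1)}>4C.$$
Let $\varepsilon>0$ be a lower bound for the gaps in Proposition 1, and for those in Proposition 2 with exponent $2M$.

Let $\rho$ be a nontrivial irreducible representation of level $q$. Write $q=q_1q_2$, where $q_2$ collects the prime powers of $q$ with exponent greater than $2M$, and put $r=\operatorname{rad}(q_2)$. If $q_2=1$, then $\operatorname{gap}(\rho)\ge\varepsilon$. So assume $r\ge2$. We show that no unit vector $v$ has $\delta(v)\le\varepsilon/2$.

Suppose that $v$ is such a vector. Write $\rho=\rho_1\otimes\rho_2$, with $\rho_i$ irreducible of level $q_i$ and dimension $d_i$.

First apply Lemma 3.2 to $N=\Omega_{q_2}$. By Proposition 1, an irreducible representation of $\Omega/N$ of gap less than $\varepsilon$ has level at most $r^L$. So
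$$\Delta\le\sum_{q'\le r^L}[\Omega:\Omega_{q'}]\le r^{L(d^2+1)}.$$
The group $N$ acts only on the first tensor factor, so $\rho(N)$ spans an algebra of dimension at most $d_1^2$. Therefore
$$d_1^2\ge\tfrac12\,d_1d_2\,r^{-L(d^2+1)}.\tag{8}$$

Now put $c=r^M$ and apply Lemma 3.2 to $N=\Omega_{q_1c}$. Here $\Delta=1$ by Proposition 2. The group $N$ acts only on the second factor. It contains $\Omega_{q/c}$, and commutes with it modulo $\Omega_q$ by (1). Let $\Xi$ be the set of weights of $\rho$ on $\Omega_{q/c}/\Omega_q$. Then $\rho_2(N)$ is block diagonal, with $|\Xi|$ blocks of size $d_2/|\Xi|$. Therefore
$$d_2^2/|\Xi|\ge\tfrac12\,d_1d_2.\tag{9}$$

Multiplying (8) by (9) gives $|\Xi|\le4r^{L(d^2+1)}$. On the other hand $c^2\mid q$, so Lemma 1.2 and (5) give $|\Xi|\ge r^{\tau M}/C$. This contradicts the choice of $M$. Hence $\operatorname{gap}(\rho)\ge\varepsilon^2/(8|S|)$, and the theorem follows. ∎

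## 5. Semisimple groups

The same proof gives a more general result if the levels are allowed to be ideals.

**Theorem 2 (Semisimple groups).** *If the identity component of the Zariski closure of $\Gamma\subset\mathrm{SL}_d(\mathbb Z)$ is semisimple, the action of $\Gamma$ on $\Omega$ has a spectral gap.*

Tang and Zhang [TZ] proved this for $\mathrm{SL}_2\times\mathrm{SL}_2$. He and de Saxcé point to such an application in [HS3], whose main theorem we now use in place of Theorem B. We need only the following case.

**Theorem C ([HS3, Theorem 1.1]).** *Let $\nu$ be a finitely supported probability on $\mathrm{SL}_D(\mathbb Z)$ that generates a group with connected semisimple Zariski closure. Let $V_0$ be the sum of the irreducible subspaces of $\mathbb R^D$ on which this group is bounded. Let $a\in\mathbb Z^D$ have an orbit that spans $(\mathbb R^D)^*$. Then there are $\alpha,C_0>0$ with the following property. If $0<\eta<\frac12$, $n\ge C_0\log(1/\eta)$ and $|\widehat{\nu^{*n}*\delta_y}(a)|\ge\eta$, then $y$ is within $C_0e^{-\alpha n}$ of a point $y'+u$. Here $y'$ is rational of denominator at most $\eta^{-C_0}$, and $u\in V_0$ has norm at most $\eta^{-C_0}$.*

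*Proof of Theorem 2.* By Appendix A we may take $G$ simply connected. Then $G=\prod_i\operatorname{Res}_{K_i/\mathbb Q}G_i$, with $G_i\subset\mathrm{SL}_d$ absolutely simple over a number field $K_i$. Let $\mathcal O$ be the product of the rings of integers of the $K_i$, and use matrices over $\mathcal O$. Take $k$ divisible by $2$ and by all ramified primes. Put $\mathfrak g=\operatorname{Lie}(G)\cap M_d(\mathcal O)$ and $R=\operatorname{End}_{\mathcal O}(\mathfrak g)$.

We first prove Proposition 1.4 for this ring $R$. Let $\Gamma$ act on $\widehat R$ through left multiplication by $\operatorname{Ad}\Gamma$. The simple ideals of $\mathfrak g_{\mathbb C}$ are pairwise inequivalent irreducible $G$-modules, so $\operatorname{Ad}\Gamma$ spans $R\otimes\mathbb C$. Theorem C therefore applies with $a=1$.

A rational vector of $V_0$ has a finite orbit, so it is fixed by $G$, and hence is zero. Also $V_0$ is a sum of isotypic components, so it is defined over a number field. Liouville's inequality then gives $\operatorname{dist}(x,V_0)\gg\|x\|^{-O(1)}$ for nonzero integer vectors $x$.

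Let $\psi$ have large order $m$, and suppose that $|\mathbb E\,\psi(\operatorname{Ad}h)|\ge\eta=m^{-1/(2C_0)}$. With $y'$ from Theorem C, the point $\psi-y'$ is nonzero and has order at most $m^2$. Lift it near $u$ and clear denominators. This gives a nonzero integer vector of norm $O(m^3)$ within $O(m^2e^{-\alpha n})$ of $V_0$. So $n=O(\log m)$. This proves the first bound of Proposition 1.4, and the rest follows as before.

Now let the levels and their divisors be ideals of finite index in $\mathcal O$. Read "prime" as "maximal ideal", and measure ideals by their norm in all inequalities. Read the "order" of an element or character of an $\mathcal O$-module as its annihilator. The facts used in Parts 1 to 4 remain true, as follows.

- The relations (1) and Lemma 1.1 are proved in the same way at each completion of $\mathcal O$; see the end of Appendix B. Lemma 1.2 follows from them.
- A character of $R$ of additive order $m$ has an annihilator of norm between $m$ and $m^{\operatorname{rank}\mathcal O}$. So Proposition 1.4 holds for annihilators, with a smaller $\tau$.
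- The module $\mathfrak g$ is locally free, so $RX=\mathfrak g/c\mathfrak g$ whenever $X$ has annihilator $c$. This gives (3), (4) and (5).
- Corollary 1.3 and Proposition 3.1 are needed only for rational integer moduli, where their proofs are unchanged. They imply Proposition 2, because an ideal with exponents at most $M$ divides the $M$-th power of a square-free integer.
- An ideal of norm $m$ has $m^{o(1)}$ divisors, and at most $x^{O(1)}$ ideals have norm at most $x$. The second fact changes only the exponent $L(d^2+1)$ in Part 4, and with it the choice of $M$.

With these readings, Parts 2 and 4 apply as written. ∎

## Appendix A. Reduction to a congruence subgroup

We justify the assumptions of §1.1 for any $\Gamma$ whose Zariski closure has semisimple identity component $G^\circ$. The argument is standard; compare [SG, HS1]. It uses two classical theorems.

- *Borel* [Bo, Théorème 8.9]. A $\mathbb Q$-isogeny maps arithmetic groups to arithmetic groups.
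- *Strong approximation* [MVW, N]. Let $H$ be a connected, simply connected, semisimple $\mathbb Q$-group of matrices. A finitely generated Zariski-dense subgroup of $H(\mathbb Z)$ has open closure in $H(\widehat{\mathbb Z})$.

Let $\iota:H\to G^\circ$ be the simply connected cover, with any embedding of $H$ in a special linear group over $\mathbb Q$. By Borel's theorem, $\Lambda=H(\mathbb Z)\cap\iota^{-1}(\Gamma)$ maps onto a subgroup of finite index in $\Gamma$. So $\Lambda$ is Zariski dense in $H$.

Choose a finitely generated $\Lambda_1\subset\Lambda$ whose Zariski closure has maximal dimension, and let $H_1$ be the identity component of that closure. By maximality, each element of $\Lambda$ normalizes $H_1$ and has a positive power in it. Thus $H_1$ is normal in $H$, and the image of $\Lambda$ in $H/H_1$ is a torsion group of rational matrices, hence finite. So $H_1=H$.

By strong approximation, the closure of $\Lambda_1$ contains $U=\{g\in H(\widehat{\mathbb Z}):g\equiv1\bmod k\}$ for every sufficiently divisible $k$. The group $\Lambda_2=\Lambda_1\cap U$ is finitely generated, Zariski dense in $H$ and dense in $U$. So the pair $(\Lambda_2,U)$ is as in §1.1.

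Suppose that this pair has a spectral gap, with finite set $S$. The map $\iota$ is continuous on finite adelic points, and $U$ has finite index in the closure of $\Lambda$. So $\iota(U)$ is a closed subgroup of finite index in $\Omega$. The set $\iota(S)$ gives a uniform gap in all irreducible representations of $\Omega$ that have no nonzero $\iota(U)$-fixed vector. The others occur in $L^2(\Omega/\iota(U))$, so they are finite in number. Since $\Gamma$ is dense, adding finitely many of its elements to $\iota(S)$ gives a gap in each nontrivial one. Hence the action of $\Gamma$ on $\Omega$ has a spectral gap.

## Appendix B. The logarithm

*Proof of Lemma 1.1.* The groups $\Omega_b$ and $\Omega_{bc}$ differ only at the primes $p\mid c$. Fix such a prime and put $e=\operatorname{val}_p(kb)$. Then $e\ge1$, and $e\ge2$ if $p=2$. So the series $\exp$ and $\log$ are inverse isometries between $p^eM_d(\mathbb Z_p)$ and $1+p^eM_d(\mathbb Z_p)$, and they commute with conjugation.

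Let $X\in p^eM_d(\mathbb Z_p)$, and let $F$ be a polynomial that vanishes on $G$. The function $t\mapsto F(\exp tX)$ is a power series converging on $\mathbb Z_p$, so it vanishes identically if it has infinitely many zeros. If $\exp X\in G$, it vanishes on $\mathbb Z$. If $X\in\operatorname{Lie}(G)$, it vanishes near $0$. So each of these two conditions is equivalent to $\exp(\mathbb Z_pX)\subset G$.

It follows that $\log$ maps the $p$-component of $\Omega_b$ isometrically onto $kb\,\mathfrak g\otimes\mathbb Z_p$. Define
$$\ell(g)=(kb)^{-1}\log g\bmod c,$$
prime by prime. This map has the properties in the first assertion.

Since $k$ is even, the series gives $\log g\equiv g-1\bmod kb^2$. Also $gg'-1\equiv(g-1)+(g'-1)\bmod kb^2$. So $\ell$ is a homomorphism when $c\mid b$. ∎

In Part 5, the same proof is applied in a completion $\mathcal O_{\mathfrak p}$, dividing by a local generator of $kb$. The choice of $k$ there ensures that $\operatorname{val}_{\mathfrak p}(kb)>\operatorname{val}_{\mathfrak p}(p)/(p-1)$, which is the condition for $\exp$ and $\log$ to be inverse isometries. It also ensures the congruence for $\log g$.
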